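# Limit distributions for the eigenvalues of nonselfadjoint elliptic operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ be a strongly elliptic pseudodifferential operator of order $m$ on a closed manifold of dimension $n\ge2$, with complex principal symbol $p$. Its singular values obey Weyl's law. For the eigenvalues, the law (\*) $N(r)\sim c_pr^{n/m}$ is known when $\arg p$ is constant, and almost surely under suitable random perturbations.

We show that whenever $\{\operatorname{Re}p,\operatorname{Im}p\}\not\equiv0$, the quotient $N(r)/r^{n/m}$ has no limit for a generic operator with the same full symbol as $P$. Under a nondegeneracy condition we determine all limit distributions of the rescaled eigenvalues. They are exactly the positive measures whose logarithmic potential lies below that of the Weyl measure and agrees with it outside the range of $p$, and a generic operator has every one of them. Eigenvalue asymptotics also fail for the singular Green term in Krein's resolvent formula, and for differential operators with a generic smooth potential.

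## Introduction

Elliptic boundary value problems with complex coefficients or oblique derivatives are in general not selfadjoint. Consider for instance the singular Green operator
$$G=\widetilde A^{-1}-A_\gamma^{-1},\tag{i}$$
which compares a Neumann-type realization and the Dirichlet realization of a second-order strongly elliptic operator. Its singular values have Weyl asymptotics; cf. Birman and Solomyak [BS80] and Grubb [G84] for smooth data, and Grubb [G14] for nonsmooth coefficients and boundaries. The eigenvalue formulas in [G14] require selfadjointness. Since the nonzero eigenvalues of $G$ are those of a pseudodifferential operator ($\psi$do) on the boundary, one is led to ask what the symbol of a nonselfadjoint elliptic operator says about its eigenvalues.

Let $P$ be a classical $\psi$do of order $m>0$ on a closed manifold of dimension $n\ge2$, whose principal symbol $p$ has positive real part. We call the image $\nu$ of $(2\pi)^{-n}dx\,d\xi$ under $p$ the *Weyl measure*. The singular values suggest that the number $N(r)$ of eigenvalues of modulus $\le r$ should satisfy
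$$N(r)\sim c_p\,r^{n/m},\qquad c_p=\nu(\{|z|\le1\}).\tag{ii}$$
This is classical when $\arg p$ is constant, cf. Agranovich [A94]. For variable argument, Agranovich and Markus [AM89] found the order of growth of $N(r)$ under further assumptions, and gave examples with unusual asymptotic formulas. Other non-Weyl laws were obtained for analytic operators in two dimensions by Melin and Sjöstrand [MS03]. On the other hand, small random perturbations restore Weyl's law, cf. Hager and Sjöstrand [HS08] and Bordeaux Montrieux and Sjöstrand [BMS10]. To our knowledge it has remained open whether $N(r)/r^{n/m}$ must have a limit, and which eigenvalue distributions are compatible with a given symbol.

We address both questions. Let $\operatorname{Lim}(P)$ be the set of limit points, for $r\to\infty$, of the measures $r^{-n/m}\sum_j\delta_{\lambda_j/r}$. Each of them has the form
$$\mu=\nu-\tfrac1{2\pi}\Delta D\ge0,\qquad D\ge0,\quad D=0\text{ outside the range of }p.\tag{iii}$$
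This is a version of Weyl's inequalities between eigenvalues and singular values. Our main result, Theorem 5.4, is a converse, in the spirit of Horn's theorem [Ho54] for matrices:

*For a nondegenerate symbol and a generic smoothing operator $S$, the set $\operatorname{Lim}(P+S)$ consists of all the measures* (iii).

It applies, for example, when $p=a(x)|\xi|^2$ and $\arg a$ is a Morse function. Under the sole assumption $\{\operatorname{Re}p,\operatorname{Im}p\}\not\equiv0$ we show that generically
$$\liminf_{r\to\infty}N(r)r^{-n/m}<c_p<\limsup_{r\to\infty}N(r)r^{-n/m}.$$
If only potentials are allowed as perturbations, we do not obtain the classification. We do prove that the limit fails to exist for a class of differential operators that includes $-\operatorname{div}\big((1+i\varepsilon\cos x_1)\nabla\big)+V$ on the torus, for every $\varepsilon>0$ and generic smooth $V$.

The eigenvalues will be moved by an operator of rank one, as in pole placement in control theory (Wonham [W67]). The difficulty is that this operator must be smaller than any prescribed negative power of the frequency, and yet move a positive proportion of the eigenvalues over distances comparable to their size. We first insert a small proportion of auxiliary eigenvalues, whose eigenvectors are built from Hörmander's quasimodes so as to be almost linearly dependent in a prescribed way. The dependence makes it cheap to move these eigenvalues. The others can then be moved at an exponentially small additional cost.

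*Contents.* Section 1 introduces the relevant classes of measures. Section 2 proves (iii) and a criterion for Weyl's law, by determinant estimates. The quasimodes are prepared in Section 3, and the perturbation is constructed in Section 4. Section 5 gives the classification. Section 6 treats singular Green operators and differential operators.

## 1. The setting

### 1.1 Some notation

Throughout, $X$ is a compact connected Riemannian manifold without boundary, of dimension $n\ge2$, with Laplacian $\Delta_X$. The norms in $L_2(X)$ and $H^s(X)$ are denoted $\|\cdot\|$ and $\|\cdot\|_s$. The operators with $C^\infty$ kernel form a Fréchet space $\Psi^{-\infty}$, with the norms $\|S\|_{(s)}=\|S\|_{\mathcal L(H^{-s},H^s)}$, $s\in\mathbb N$. A property is *generic* if it holds on a dense $G_\delta$ set.

In $\mathbb C$ we write $B(z,r)$ for discs, $dA$ for area measure and $\Delta$ for the Laplacian. Positive Radon measures carry the vague topology, which has a countable base. Constants $C,c>0$ are independent of the small parameter $h$ and may change from line to line.

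$P$ is a scalar classical $\psi$do of order $m>0$ with $\operatorname{Re}p>0$ on $T^*X\setminus0$, acting in $L_2(X)$ with domain $H^m(X)$. Its eigenvalues $\lambda_j$ are repeated according to algebraic multiplicity. We set
$$P_h=h^mP,\qquad \mu_h(P)=h^n\sum_j\delta_{h^m\lambda_j},$$
so that $\operatorname{Lim}(P)$ is the set of limit points of $\mu_h(P)$ for $h\to0$.

### 1.2 Defects

The closure of the range of $p$ is a sector $\Lambda=\{re^{i\theta}\mid r\ge0,\ \theta_-\le\theta\le\theta_+\}$. Define
$$b=\{\operatorname{Re}p,\operatorname{Im}p\},\qquad\Lambda_0=p(\{b<0\}),$$
where $\{f,g\}=\partial_\xi f\cdot\partial_xg-\partial_xf\cdot\partial_\xi g$. Where $b\ne0$, the map $p$ is a submersion. Hence $\Lambda_0$ is an open cone, and $\nu\ge c\,dA$ on each compact subset of it.

For $\psi\in C_0^\infty(\,]0,\infty[\,)$, the function $\psi(\operatorname{Re}p)\,b=\{\operatorname{Re}p,\psi(\operatorname{Re}p)\operatorname{Im}p\}$ has integral zero. Therefore $\Lambda_0\ne\emptyset$ if and only if $b\not\equiv0$.

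**Definition 1.1.** A *defect* is a function $D\ge0$ in $L_{1,\mathrm{loc}}(\mathbb C)$, vanishing outside $\Lambda$, such that $\mu_D=\nu-\frac1{2\pi}\Delta D$ is a positive measure. The set of all $\mu_D$ is denoted $\mathcal M(p)$. The subset where $D$ has compact support in $\Lambda_0$ is denoted $\mathcal M_0(p)$.

For example, one gets an element of $\mathcal M_0(p)$ by removing from $\nu$ a small multiple of area measure on a closed disc in $\Lambda_0$ and putting that mass at the centre. If $\arg p$ is constant, then $\mathcal M(p)=\{\nu\}$.

By homogeneity, $\nu=e^{nt/m}dt\,d\sigma(\theta)$ in the coordinates $z=e^{t+i\theta}$, where $\sigma$ is a finite measure on $[\theta_-,\theta_+]$.

**Definition 1.2.** The symbol $p$ is *nondegenerate* if:

$1^\circ$ $\theta_-<\theta_+$, and $\Lambda_0$ is the whole interior of $\Lambda$.

$2^\circ$ Near each endpoint $\theta_\pm$, the measure $\sigma$ has a density that lies between two positive multiples of a power of the distance to that endpoint.

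**Example 1.3.** Let $p=a(x)|\xi|^2$ with $\operatorname{Re}a>0$. Then
$$b=2|p|\,|a|\,\langle\xi,d\arg a\rangle.\tag{1.1}$$
Suppose that $\arg a$ is a Morse function. Each level set strictly between the extreme values separates $X$. It is therefore infinite and contains a regular point, which gives $1^\circ$. The Morse lemma gives $2^\circ$, with the power $n/2-1$.

## 2. Spectral estimates by determinants

The estimates in this section are of a known type, cf. Melin and Sjöstrand [MS02] and Hager and Sjöstrand [HS08], and for matrices Guionnet, Wood and Zeitouni [GWZ14]. We prove the versions that we need.

### 2.1 Upper estimates

Fix $R\ge1$. By Gårding's inequality we can choose $0\le\omega\in C_0^\infty(\mathbb R)$ such that $E=\omega(-h^2\Delta_X)$ and $\tilde p=p+\omega(|\xi|^2)$ satisfy $\operatorname{Re}(P_h+E)\ge4R$ for small $h$, and $\operatorname{Re}\tilde p\ge4R$. The rank of $E$ is $O(h^{-n})$.

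Let $T$ be an $h$-dependent operator with $\|T-P_h\|=O(h)$. For $|z|\le2R$, set
$$M(z)=(T-z)(T+E-z)^{-1}=I-E(T+E-z)^{-1}.$$
The zeros of $\det M(z)$ are the eigenvalues of $T$, with their algebraic multiplicities ([GK69], Ch. IV). Let $s_i(z)$ be the eigenvalues of $|M(z)|$. They are bounded, and all but $O(h^{-n})$ of them equal $1$. For $0<\tau\le\frac12$ define
$$f=h^n\log|\det M|=h^n\sum_i\log s_i,\qquad f_\tau=h^n\sum_i\log\max(s_i,\tau),$$
$$U=(2\pi)^{-n}\!\int\log\Big|\frac{p-z}{\tilde p-z}\Big|\,dx\,d\xi,\qquad U_\tau=(2\pi)^{-n}\!\int\log\max\Big(\Big|\frac{p-z}{\tilde p-z}\Big|,\tau\Big)dx\,d\xi.$$
Write $\mu^T=\mu_h(h^{-m}T)$. In $B(0,2R)$ we have $\Delta f=2\pi\mu^T$ and $\Delta U=2\pi\nu$, and $U_\tau$ decreases to $U$ for $\tau\to0$.

**Lemma 2.1.** *Let $\beta=\min(\frac12,m,\frac nm)$. For $|z|,|z'|\le2R$:*

$1^\circ$ $|f_\tau(z)-f_\tau(z')|\le C|z-z'|/\tau$.

$2^\circ$ *For fixed $\tau$, $f_\tau\to U_\tau$ uniformly for $h\to0$.*

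$3^\circ$ $\#\{i\mid s_i(z)\le\tau\}\le C\tau^\beta h^{-n}$ *when* $h^\beta\le\tau\le\frac12$.

*Proof.* $1^\circ$ follows from the bound on the rank and $\|M(z)-M(z')\|\le C|z-z'|$.

$2^\circ$. By $1^\circ$ and polynomial approximation, it suffices to show for fixed $z$ and $k\ge1$ that
$$h^n\operatorname{tr}(M^*M-I)^k\to(2\pi)^{-n}\int\Big(\Big|\frac{p-z}{\tilde p-z}\Big|^2-1\Big)^kdx\,d\xi.$$
Take $\omega_1\in C_0^\infty(\mathbb R)$ equal to $1$ near $0$. Replace $T$ by $P_h\big(1-\omega_1(-h^2\Delta_X/\delta)\big)$, and $p$ by $p\,(1-\omega_1(|\xi|^2/\delta))$. The change in operator norm is $O(\delta^{m/2})+o(1)$, and so is the change in both sides above. The new operator is a standard semiclassical $\psi$do, for which the assertion follows from the symbol calculus and the trace formula (cf. Zworski [Z12], Ch. 14). Finally let $\delta\to0$.

$3^\circ$. Let $\|Mv\|\le\tau\|v\|$, and set $u=(T+E-z)^{-1}v$. Since $v=Mv+Eu$, we have $\|v\|\le C\|u\|$. Hence $\|(P_h-z)u\|\le C\tau\|u\|$ and $h^m\|u\|_m\le C\|u\|$. As $[P,P^*]$ has order $2m-1$,
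$$\|(P_h-z)^*u\|^2\le\|(P_h-z)u\|^2+Ch^{2m}\|u\|^2_{m-\frac12}\le C\tau^2\|u\|^2.$$
Thus $\|(\operatorname{Re}P_h-\operatorname{Re}z)u\|\le C\tau\|u\|$.

The number in question is therefore at most the number of eigenvalues of the selfadjoint elliptic operator $\operatorname{Re}P_h$ within distance $C\tau$ of $\operatorname{Re}z$. By Hörmander [H68], the counting function of $\operatorname{Re}P$ is $cr^{n/m}+O(r^{(n-1)/m})$. This gives the bound $C(\tau^{\min(1,n/m)}+h)h^{-n}$. $\square$

**Theorem 2.2.** *Every sequence $h\to0$ has a subsequence along which $\mu_h(P)$ converges, and $\operatorname{Lim}(P)\subset\mathcal M(p)$.*

*Proof.* Take $T=P_h$. The subharmonic functions $f$ are bounded above, and $\limsup f\le U$ by Lemma 2.1.

If $z\notin\Lambda$, Gårding's inequality for a suitable rotation $e^{i\vartheta}P$ shows that $(P_h-z)^{-1}$ is bounded uniformly for small $h$. Then so is $M(z)^{-1}=I+E(P_h-z)^{-1}$. Hence $f(z)=f_\tau(z)$ for small fixed $\tau$, and $f(z)\to U(z)$.

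The functions $f$ are therefore relatively compact in $L_{1,\mathrm{loc}}(B(0,2R))$ ([H83], Th. 4.1.9). For each limit $f_0$, the function $D=U-f_0$ is nonnegative and vanishes outside $\Lambda$. The corresponding limit of $\mu_h(P)$ in the disc is $\nu-\frac1{2\pi}\Delta D$.

Now let $R\to\infty$ and use a diagonal sequence. The functions $D$ for different $R$ agree where both are defined, since their difference is harmonic and vanishes outside $\Lambda$. $\square$

### 2.2 Asymptotic estimates under a resolvent bound

**Proposition 2.3.** *Assume that $\|T-P_h\|=O(h)$ and that, for some $C$,*
$$\int_{|z|<2R}\|(T-z)^{-1}\|\,dA\le h^{-C}.\tag{2.1}$$
*Then $\mu^T\to\nu$ in $B(0,2R)$, and*
$$\mu^T(B(z,r))\le Cr^{\beta/2}\quad\text{for }|z|\le R,\ h^\beta\le r\le\tfrac14.\tag{2.2}$$

*Proof.* The smallest $s_i(z)$ is at least $(1+C\|(T-z)^{-1}\|)^{-1}$. For $\tau\ge h^\beta$, Lemma 2.1 $3^\circ$ gives
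$$0\le f_\tau-f=h^n\int_0^\tau\#\{i\mid s_i\le t\}\frac{dt}t\le C\tau^\beta+Ch^{\beta^2}\log\big(2+\|(T-z)^{-1}\|\big).$$
By (2.1) and the concavity of the logarithm, the last term has mean value $O(h^{\beta^2}|\log h|)$ on every disc of radius $\ge h$ in $B(0,2R)$. Letting first $h$ and then $\tau$ go to $0$, we find that $f\to U$ in $L_1$. This proves the first statement.

For the second, take $0\le\psi\in C_0^\infty(B(z,2r))$ with $\psi=1$ on $B(z,r)$ and $|\Delta\psi|\le Cr^{-2}$. Then
$$2\pi\mu^T(B(z,r))\le\int\big(f-f_\tau(z)\big)\Delta\psi\,dA\le C\big(r/\tau+\tau^\beta+h^{\beta^2}|\log h|\big).$$
The choice $\tau=r^{1/2}$ gives (2.2). $\square$

## 3. Families of quasimodes

### 3.1 Gaussian beams

We use the complex WKB construction of Hörmander [H60], in the semiclassical form found in Dencker, Sjöstrand and Zworski [DSZ04]. Each point of $\{b<0\}$ has a neighbourhood such that for $\rho=(x_\rho,\xi_\rho)$ in it there are functions, given in local coordinates by
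$$e_\rho(x)=h^{-n/4}a(x,\rho;h)\,e^{i\varphi(x,\rho)/h},$$
$$\varphi=\xi_\rho\cdot(x-x_\rho)+O(|x-x_\rho|^2),\qquad\operatorname{Im}\varphi\ge c|x-x_\rho|^2,$$
which satisfy
$$\|e_\rho\|=1+o(1),\qquad(P_h-p(\rho))e_\rho=O(h^\infty).\tag{3.1}$$
Here $\varphi$ is smooth, and $a$ is bounded in $C^\infty$ with compact support in $x$. The construction solves the eikonal and transport equations to infinite order at $x=x_\rho$, by a recursion for Taylor coefficients that depend smoothly on $\rho$. The error in (3.1) is thus $O(h^\infty)$ with all derivatives in $(x,\rho)$. Only finitely many such neighbourhoods will be used.

Gaussian decay and integration by parts give
$$|(e_\rho,e_{\rho'})|\le C_k\big(1+h^{-1/2}\operatorname{dist}(\rho,\rho')\big)^{-k}\quad\text{for all }k.\tag{3.2}$$
Given $\rho_0$, set $\tilde e_\rho=e^{i\xi_{\rho_0}\cdot(x_\rho-x_{\rho_0})/h}e_\rho$. The first $\rho$-derivatives of its phase are $O(|x-x_\rho|+|\xi_\rho-\xi_{\rho_0}|)$, so
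$$\|\partial_\rho^\alpha\tilde e_\rho\|\le C_\alpha h^{-|\alpha|/2}\quad\text{for }|\rho-\rho_0|\le h^{1/2}.\tag{3.3}$$

Let $\mathcal V$ be the span of the eigenfunctions of $-\Delta_X$ with eigenvalue $\le h^{-4}$. Then
$$\dim\mathcal V\le Ch^{-2n},\qquad\|v\|_s\le C_sh^{-2s}\|v\|\quad\text{for }v\in\mathcal V,\ s\ge0.\tag{3.4}$$
Since $\|e_\rho\|_s=O(h^{-s})$, projection onto $\mathcal V$ changes $e_\rho$ by $O(h^\infty)$ in $C^\infty$, and similarly for the $\rho$-derivatives. We may therefore assume that $e_\rho\in\mathcal V$.

### 3.2 A normalized family

**Proposition 3.1.** *For each nonempty compact $Z\subset\Lambda_0$ there is an $\eta_0>0$ such that the following holds for small $h$. Let $(\lambda_k)$ be a finite family in $Z$ with at most $\eta_0h^{1-n}$ members in any disc of radius $h^{1/2}$. Then there are vectors $v_0,e_k\in\mathcal V$, and a smooth function $w\colon\mathbb C\to\mathcal V$ supported within distance $h^{1/2}$ of $Z$, with the following uniform estimates:*

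$1^\circ$ $\|v_0\|\le Ch^{-1}$ *and* $\|\partial^\alpha w\|\le C_\alpha h^{-|\alpha|/2}$. *Moreover, $(w(z),v_0)=1$ near $Z$, and $(e_k,v_0)=0$.*

$2^\circ$ $(P_h-z)w(z)$, $(P_h-z)\bar\partial w(z)$ *and* $(P_h-\lambda_k)e_k$ *are $O(h^\infty)$ in $C^\infty(X)$.*

$3^\circ$ *The Gram matrix of the $e_k$ lies between $\frac12I$ and $2I$. The scalar products $(w(z),e_k)$ and $(\bar\partial w(z),e_k)$ are $O(h^\infty)$.*

*Proof.* Choose finitely many compact boxes in $\{b<0\}$, with coordinates $(z,y)$ where $z=p(\rho)$ and $y$ runs through the unit ball of $\mathbb R^{2n-2}$. We take them so that Gaussian beams are defined on each, and so that the interiors of their projections cover $Z$.

For a small fixed $\delta$, take a partition of unity on $\mathbb C$ by lattice translates $\chi_i$ of a function at scale $\delta h^{1/2}$, with $\operatorname{supp}\chi_i\subset B(z_i,\delta h^{1/2})$. Keep those $\chi_i$ whose supports meet $Z$.

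We now select points in prescribed fibres of $p$, one after another. Suppose that a point over $z$ must keep a distance $r$ from an earlier point $\rho'$. This is a restriction only if $|p(\rho')-z|\le Cr$, and it then excludes a set of $y$ of measure $\le Cr^{2n-2}$.

First choose $\rho_i=(z_i,y_i)$ with mutual distances $\ge h^{2/5}$. This is possible, since the excluded measure at each stage is $O(h^{-1/5}h^{2(2n-2)/5})=o(1)$.

Next choose $\rho'_k$ over $\lambda_k$, at distance $\ge h^{2/5}$ from all $\rho_i$ and with mutual distances $\ge Bh^{1/2}$. The excluded measure is at most $o(1)+C\eta_0B^{2n}$. By (3.2) and Schur's test we can fix $B$ so large that the Gram matrix of $e_k=e_{\rho'_k}$ is within $\frac14$ of $I$. We then fix $\eta_0$ so small that the selection is possible.

Put $\rho_i(z)=(z,y_i)$ and
$$v_0=\sum_ie_{\rho_i},\qquad w(z)=\sum_i\chi_i(z)\frac{e_{\rho_i(z)}}{(e_{\rho_i(z)},v_0)}.$$
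In the $i$th quotient we may replace $e$ by $\tilde e$, formed with $\rho_0=\rho_i$. The denominator is then $1+O(\delta)+o(1)$ on $\operatorname{supp}\chi_i$, by (3.2) and (3.3). Scalar products of beams at distance $\ge\frac12h^{2/5}$ are $O(h^\infty)$, and by interpolation so are their $z$-derivatives.

All the assertions now follow from (3.1)–(3.3), since $\bar\partial$ commutes with $P_h-z$, except that so far $(e_k,v_0)$ is only $O(h^\infty)$. We make it zero by subtracting an $O(h^\infty)$ multiple of $v_0$ from $e_k$. $\square$

## 4. Perturbations with a prescribed eigenvalue distribution

In this section $b\not\equiv0$, and $\mu=\mu_D\in\mathcal M_0(p)$ is fixed.

### 4.1 Two rational functions

Choose a nonempty finite union $Z_0$ of disjoint closed annular sectors in $\Lambda_0$, with $\operatorname{supp}D$ in its interior and $\nu(\partial Z_0)=0$. Let $\nu_0$ and $\mu_0$ be the restrictions of $\nu$ and $\mu$ to $Z_0$. Since $\nu_0-\mu_0=\frac1{2\pi}\Delta D$, they have the same mass, and
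$$\int\log|z-\zeta|\,d(\nu_0-\mu_0)(\zeta)=D(z)\ge0.\tag{4.1}$$

The complement of $Z_0$ is connected. By Hilbert's lemniscate theorem ([R95], Sect. 5.5), there is a polynomial whose modulus outside a given neighbourhood of $Z_0$ exceeds its maximum on $Z_0$. Rescaling it and taking a power, we obtain a polynomial $g$ with
$$|g|<1\text{ on }Z_0,\qquad Z:=\{|g|\le9\}\subset\Lambda_0,\qquad g'\ne0\text{ where }1\le|g|\le9.$$
For a fixed $\eta\in\,]0,1[\,$, let $\ell$ be the integer part of $\eta h^{-n/2}$, and define
$$\Theta_0=\prod_{i=1}^\ell(g^\ell-2^{\ell+i}),\qquad Q_0=\frac{g^{\ell^2}}{\Theta_0}=\prod_{i=1}^\ell\big(1-2^{\ell+i}g^{-\ell}\big)^{-1}.$$

**Lemma 4.1.** *The zeros $\lambda_k$ of $\Theta_0$ are simple and lie in $\{2<|g|\le4\}$. For small $h$, a disc of radius $h^{1/2}$ contains at most $C\eta^2h^{1-n}$ of them, with $C$ independent of $\eta$. Moreover,*
$$Q_0=1+\sum_k\frac{r_k}{z-\lambda_k},\qquad\sum_k|r_k|\le Ch^{-n},$$
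$$|Q_0-1|\le C2^{-\ell}\ \text{ where }|g|\ge8,\qquad|\Theta_0|\ge2^{\ell^2}\ \text{ where }|g|\le1.$$

*Proof.* The values $g(\lambda_k)$ are the products of the numbers $2^{1+i/\ell}$ with $\ell$th roots of unity. Distinct values are at least $c/\ell$ apart. The count follows, since $g$ is Lipschitz on $Z$ and at most $(\deg g)$-to-one.

At a pole, the singular factor of $Q_0$ has residue $g/(\ell g')$. The product of the other factors has modulus at most $\prod_{i\ge1}(1-2^{-i})^{-1}$. This bounds the $r_k$. The last two estimates are read off from the products. $\square$

The next lemma uses the sign of the defect.

**Lemma 4.2.** *Let $q_0,q_1$ be $h$-dependent monic polynomials of equal degree with zeros in $Z_0$. Assume that $h^n$ times their zero counting measures converge to $\nu_0$ and $\mu_0$, respectively. Assume also that the zeros $z_j$ of $q_0$ satisfy*
$$|z_i-z_j|\ge h^C\ \ (i\ne j),\qquad h^n\,\#\{j\mid z_j\in B(z,r)\}\le Cr^{\beta/2}\ \ (r\ge h^\beta).\tag{4.2}$$
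*Then there is a monic polynomial $\Theta_1$ of the same degree as $\Theta_0$ such that*
$$Q:=\frac{\Theta_1q_1}{\Theta_0q_0}=Q_0+\sum_k\frac{r'_k}{z-\lambda_k}+\sum_j\frac{r''_j}{z-z_j},\qquad|r'_k|,\ |r''_j|\le e^{-ch^{-n}}.\tag{4.3}$$

*Proof.* By (4.1), $h^n\log|q_1/q_0|\to0$ uniformly on compact subsets of $\mathbb C\setminus Z_0$. We claim that also
$$\max_j|q_1(z_j)/q_0'(z_j)|\le e^{o(h^{-n})}.\tag{4.4}$$
Fix $r>0$. Averaging (4.1) over circles of radius $r$ gives
$$\int\log\max(|z-\zeta|,r)\,d(\mu_0-\nu_0)(\zeta)\le0.$$
This kernel is continuous. The convergence of the counting measures therefore yields, uniformly in $j$,
$$h^n\log\Big|\frac{q_1(z_j)}{q_0'(z_j)}\Big|\le o(1)+h^n\int_0^r\#\{i\ne j\mid|z_i-z_j|\le t\}\frac{dt}t.$$
By (4.2), the last term is at most $Cr^{\beta/2}+Ch^{\beta^2/2}|\log h|$. Since $r$ is arbitrary, (4.4) follows.

Define $\Theta_1$ by division with remainder:
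$$g^{\ell^2}q_0=\Theta_1q_1+q_2,\qquad\deg q_2<\deg q_1.$$
Then $Q-Q_0=-q_2/(\Theta_0q_0)$. Hermite's interpolation formula on the contour $\{|g|=1\}$ reads
$$q_2(z)=\frac1{2\pi i}\oint\frac{g(\zeta)^{\ell^2}q_0(\zeta)}{q_1(\zeta)}\,\frac{q_1(\zeta)-q_1(z)}{\zeta-z}\,d\zeta.$$
If $z$ lies outside the contour, or if $q_0(z)=0$, the term with $q_1(\zeta)$ in the numerator integrates to zero. Hence $|q_2|\le e^{o(h^{-n})}|q_1|$ at all the points $\lambda_k$ and $z_j$.

The residues of $Q-Q_0$ are
$$r'_k=-\frac{r_k\,q_2(\lambda_k)}{g(\lambda_k)^{\ell^2}q_0(\lambda_k)},\qquad r''_j=-\frac{q_2(z_j)}{\Theta_0(z_j)\,q_0'(z_j)}.$$
By Lemma 4.1 and (4.4), they are bounded by $2^{-\ell^2}e^{o(h^{-n})}$. Since $\ell^2\sim\eta^2h^{-n}$, this proves (4.3). $\square$

### 4.2 The construction

**Theorem 4.3.** *Let $\mathcal O$ be a neighbourhood of $\mu\in\mathcal M_0(p)$, and let $s\in\mathbb N$. For every sufficiently small $h$ there is an $S\in\Psi^{-\infty}$ of finite rank with $\|S\|_{(s)}\le h$ and $\mu_h(P+S)\in\mathcal O$.*

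*Proof.* We may assume that $\mathcal O$ is defined by finitely many test functions. Take $R$ so large that $B(0,R)$ contains their supports and $Z$.

We shall use $\varepsilon=h^\kappa$ and $\varepsilon'=h^{\kappa'}$, where $\kappa'\ge\kappa\ge2n+1$ are fixed at the end. In Steps 1–3, exponents denoted $C$ may depend on those of $\kappa,\kappa'$ that have already been introduced.

*Step 1: Auxiliary eigenvalues.* Let $\zeta_l$ be the points of the grid $h^{3/5}(\mathbb Z+i\mathbb Z)$ in $Z$. There are $O(h^{-1/5})=o(h^{1-n})$ of them in a disc of radius $h^{1/2}$. For small $\eta$, Proposition 3.1 therefore applies to the family consisting of the $\lambda_k$ and the $\zeta_l$. It gives $v_0$, $w$ and corresponding vectors $e_k$, $e'_l$. Set
$$\phi_k=w(\lambda_k)+\varepsilon e_k,\qquad\phi'_l=\bar\partial w(\zeta_l)+\varepsilon e'_l.$$
Then
$$(\phi_k,v_0)=1,\qquad(\phi'_l,v_0)=0.\tag{4.5}$$
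For a coefficient vector $t=(t_k,t'_l)$, the scalar product with $\sum t_ke_k+\sum t'_le'_l$ shows that
$$\Big\|\sum t_k\phi_k+\sum t'_l\phi'_l\Big\|\ge c\varepsilon|t|.$$

Let $\mathcal J\subset\mathcal V$ be the span of the $\phi_k$ and $\phi'_l$. Define $S_1$ to be zero on $\mathcal J^\perp$, and
$$S_1\phi_k=-(P_h-\lambda_k)\phi_k,\qquad S_1\phi'_l=-(P_h-\zeta_l)\phi'_l.$$
Then $S_1=O(h^\infty)$ in $\Psi^{-\infty}$, and the $\phi_k,\phi'_l$ are exact eigenvectors of $P_h+S_1$. The restriction $J$ of this operator to $\mathcal J$ satisfies
$$\|(J-z)^{-1}\|\le h^{-C}\operatorname{dist}(z,\operatorname{spec}J)^{-1}.\tag{4.6}$$

These eigenvectors are almost linearly dependent. Indeed, the Cauchy–Pompeiu formula gives
$$\sum_kr_kw(\lambda_k)+\frac1\pi\int(Q_0-1)\,\bar\partial w\,dA=0.$$
By Lemma 4.1, the region $|g|\ge8$ contributes $O(h^\infty)$, and $\int_Z|Q_0-1|\,dA\le Ch^{-n}$.

Where $|g|\le8$, replace $\bar\partial w(z)$ by its Lagrange interpolant at a $d\times d$ block of grid points next to $z$. The interpolation weights are bounded, and the error is $O(h^{d/10-1/2})$ by Proposition 3.1 $1^\circ$. For large fixed $d$ we obtain numbers $\gamma_l$ with $\sum|\gamma_l|\le Ch^{-n}$ and
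$$\sum_kr_kw(\lambda_k)+\sum_l\gamma_l\,\bar\partial w(\zeta_l)=O(\varepsilon).$$
Consequently,
$$u_0:=\sum_kr_k\phi_k+\sum_l\gamma_l\phi'_l\quad\text{satisfies}\quad\|u_0\|\le C\varepsilon h^{-n}.\tag{4.7}$$

*Step 2: Weyl's law.* Let $\mathcal J'=\mathcal V\ominus\mathcal J$. Let $\Xi$ be a matrix in an orthonormal basis of $\mathcal J'$, with independent entries uniformly distributed in the unit disc. Set $S_2=\varepsilon\Xi$, extended by zero on $(\mathcal J')^\perp$, and
$$T=P_h+S_1+S_2.$$
Here $\|S_2\|\le C\varepsilon h^{-2n}$, and $T$ still acts as $J$ on $\mathcal J$.

Write $T-z$ in blocks with respect to $\mathcal J\oplus\mathcal J'\oplus\mathcal V^\perp$, for $|z|\le2R$. The last diagonal block has a uniformly bounded inverse, by Gårding's inequality. All other blocks have norm $\le h^{-C}$. Taking the Schur complement, we find
$$\|(T-z)^{-1}\|\le h^{-C}\big(1+\|(J-z)^{-1}\|\big)\big(1+\|(F(z)+\Xi)^{-1}\|\big),$$
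where the matrix $F(z)$ does not depend on $\Xi$.

By Cramer's rule, each entry of $(F+\Xi)^{-1}$, as a function of the transposed entry $t$ of $\Xi$, is either zero or of the form $(t-t_0)^{-1}$. Its expected modulus is thus at most $2$. In view of (4.6), the integral in (2.1) has expectation $\le h^{-C}$. We fix a $\Xi$ for which (2.1) holds, so that Proposition 2.3 applies to $T$.

*Step 3: Separation of the eigenvalues.* By (2.1), there is a circle $|z|=R'$, with $R\le R'\le\frac32R$, along which the resolvent norm has integral $\le h^{-C}$. Let $\mathcal W$ be the range of the corresponding Riesz projection. Then $\mathcal J\subset\mathcal W$, $\dim\mathcal W\le Ch^{-n}$ and $\|T|_{\mathcal W}\|\le h^{-C}$. Iteration of the elliptic estimate for $P$ gives
$$\|v\|_s\le h^{-C_1}\|v\|\quad\text{for }v\in\mathcal W,\tag{4.8}$$
where $C_1$ is independent of $\kappa'$.

Triangularize the compression of $T$ to $\mathcal W\ominus\mathcal J$ in an orthonormal basis. Change its diagonal entries one at a time, each by at most $\varepsilon'$, so that they are at distance $\ge\varepsilon'h^n$ from each other and from $\operatorname{spec}J$. A comparison of areas shows that this is possible. Let $S_3$ be this change, extended by zero, and set $T'=T+S_3$.

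Let $z_j$ be those of the new diagonal entries that lie in $Z_0$, and put $q_0=\prod_j(z-z_j)$. No $\lambda_k$ lies in $Z_0$, and there are only $o(h^{-n})$ points $\zeta_l$. Hence Proposition 2.3 shows that $q_0$ satisfies the hypotheses of Lemma 4.2. Choose any $q_1$ as in that lemma.

Let $\psi_j\in\mathcal W$ be a unit eigenvector of $T'$ for $z_j$. Write $\psi_j=\psi'_j+\psi''_j$ with $\psi'_j\in\mathcal J$ and $\psi''_j\perp\mathcal J$. Since $(J-z_j)\psi'_j=-(T'-z_j)\psi''_j$, (4.6) implies $\|\psi''_j\|\ge h^C$.

Now choose $v_1\in\mathcal W\ominus\mathcal J$ at random, with independent coordinates uniformly distributed in $B(0,\varepsilon')$. Each $\psi''_j$ has a coordinate of modulus $\ge h^C$. So, for a larger $C$, the event $|(\psi_j,v_0+v_1)|<h^C$ has probability at most $h^{2n}$. We can therefore fix $v=v_0+v_1$ with
$$|(\psi_j,v)|\ge h^C\quad\text{for all }j.\tag{4.9}$$
Since $v_1\perp\mathcal J$, (4.5) holds with $v$ in place of $v_0$.

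*Step 4: The perturbation of rank one.* With the numbers from (4.3), define
$$u=u_0+\sum_kr'_k\phi_k+\sum_j\frac{r''_j}{(\psi_j,v)}\,\psi_j,\qquad S_4=-(\,\cdot\,,v)\,u.$$
By (4.3), (4.8) and (4.9), $\|u-u_0\|_s$ is exponentially small.

The vector $u$ is given as a sum of eigenvectors of $T'$. By (4.5) and (4.3),
$$1+\big((z-T')^{-1}u,v\big)=1+\sum_k\frac{r_k+r'_k}{z-\lambda_k}+\sum_j\frac{r''_j}{z-z_j}=Q(z).$$
On the finite-dimensional invariant space $\mathcal W$, the determinant formula for a perturbation of rank one then gives
$$\det(z-T'-S_4)=\det(z-T')\,\frac{\Theta_1(z)\,q_1(z)}{\Theta_0(z)\,q_0(z)}.$$
The operator induced on $L_2/\mathcal W$ is unaffected by $S_3$ and $S_4$. Thus the only effect of $S_4$ on the spectrum is to replace the zeros of $\Theta_0q_0$ by those of $\Theta_1q_1$.

Set $S=h^{-m}(S_1+S_2+S_3+S_4)$. Each $\Theta_i$ has at most $\eta^2h^{-n}\deg g$ zeros. For continuous $\psi$ supported in $B(0,R)$, it follows that
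$$\limsup_{h\to0}\Big|\int\psi\,d\mu_h(P+S)-\int\psi\,d\mu\Big|\le2\eta^2\deg g\,\sup|\psi|.$$
Since $g$ does not depend on $\eta$, a small fixed $\eta$ gives $\mu_h(P+S)\in\mathcal O$ for all small $h$.

Finally, (3.4), (4.7) and (4.8) imply
$$\|S_2\|_{(s)}\le Ch^{\kappa-2n-4s},\qquad\|S_3\|_{(s)}\le h^{\kappa'-2C_1},$$
$$\|S_4\|_{(s)}\le\|u\|_s\|v\|_s\le Ch^{\kappa-n-2s}\big(h^{-1-2s}+h^{\kappa'-n-C_1}\big).$$
Choosing first $\kappa$ and then $\kappa'$ large, we obtain $\|S\|_{(s)}\le h$. $\square$

## 5. The set of limit distributions

### 5.1 Generic operators

**Theorem 5.1.** *Let $b\not\equiv0$. For generic $S\in\Psi^{-\infty}$,*
$$\overline{\mathcal M_0(p)}\subset\operatorname{Lim}(P+S)\subset\mathcal M(p).$$

*Proof.* Let $\mathcal O_i$ run through those members of a countable base of the vague topology that meet $\mathcal M_0(p)$. Consider the sets
$$\{S\in\Psi^{-\infty}\mid\mu_h(P+S)\in\mathcal O_i\text{ for some }h<1/j\},\qquad i,j\in\mathbb N.$$
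They are open, since finite systems of eigenvalues depend continuously on $S$. They are dense, by Theorem 4.3 applied to $P+S_0$ for an arbitrary $S_0\in\Psi^{-\infty}$.

By Baire's theorem their intersection is a dense $G_\delta$ set, and the first inclusion holds on it. The second inclusion is Theorem 2.2. $\square$

**Corollary 5.2.** *Let $b\not\equiv0$. For generic $S\in\Psi^{-\infty}$, the counting function of $P+S$ satisfies*
$$\liminf_{r\to\infty}N(r)r^{-n/m}<c_p<\limsup_{r\to\infty}N(r)r^{-n/m}.$$

*Proof.* If $0\le\psi\in C_0^\infty(\Lambda_0)$, then $D=\delta\psi$ is a defect for small $\delta>0$. The measure $\mu_D$ has no mass on the unit circle, and
$$\mu_D(B(0,1))=c_p-\frac\delta{2\pi}\int_0^{2\pi}(\partial_r\psi)(e^{i\theta})\,d\theta.$$
By Theorem 5.1, this number is a limit point of $N(r)r^{-n/m}$. The integral can be given either sign. $\square$

### 5.2 Nondegenerate symbols

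It remains to approximate general defects. The logarithmic cutoff used for this is a familiar device in potential theory, going back to Ahlfors and Bers.

**Lemma 5.3.** *If $p$ is nondegenerate, then $\mathcal M_0(p)$ is dense in $\mathcal M(p)$.*

*Proof.* Let $D$ be a defect. In this proof, discs, derivatives and $dA$ refer to the coordinate $\zeta=\log z=t+i\theta$. We extend $D$ and $\nu$ by zero outside the strip $\theta_-<\theta<\theta_+$. The inequality $\Delta D\le2\pi\nu$ is preserved by this conformal change.

For $\zeta$ in the strip, let $d=d(\zeta)$ be the distance to its boundary, and set
$$\vartheta(\zeta)=d^{-2}\nu(B(\zeta,8d)),\qquad H=d^{-2}D+d^{-1}|\nabla D|.$$
We claim that
$$\vartheta\,dA\le C\nu,\qquad d^{-2}\int_{B(\zeta,d/2)}H\,dA\le C\vartheta(\zeta).\tag{5.1}$$
The first inequality follows from Definition 1.2, using $2^\circ$ near the edges and $1^\circ$ elsewhere.

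For the second, rescale so that $d=1$, and write $B_r=B(\zeta,r)$. Let $\Gamma$ be the Green potential of $2\pi\nu$ in $B_8$, so that $\|\Gamma\|_{W^1_1(B_8)}\le C\nu(B_8)$. The function $D+\Gamma$ is nonnegative and superharmonic in $B_8$. It equals $\Gamma$ on a disc of radius $1$ that lies in $B_3$ and outside the strip. By the weak Harnack inequality, its norm in $L_1(B_4)$ is at most $C\nu(B_8)$. For a superharmonic function this also bounds the norm in $W^1_1(B_1)$, which proves (5.1).

Let $\chi\in C_0^\infty(\mathbb R)$ satisfy $0\le\chi\le1$ and $\chi=1$ near $0$. For small $\delta>0$, the function
$$\psi=\chi(\delta t)\,\chi\big(\delta\log(\theta-\theta_-)\big)\,\chi\big(\delta\log(\theta_+-\theta)\big)$$
has compact support in the strip, and $d|\nabla\psi|+d^2|\Delta\psi|\le C\delta$. Hence
$$\Delta(\psi D)\le2\pi\nu+F,\qquad F=C\delta H\,1_{\operatorname{supp}\psi}.$$

We next spread out the error $F$. Let $k_{\zeta'}\ge0$ be the logarithmic potential, with kernel $\frac1{2\pi}\log|\cdot|$, of the uniform probability measure on $B(\zeta',d(\zeta')/4)$ minus the unit mass at $\zeta'$. It vanishes outside that disc. Set
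$$D_1=\int k_{\zeta'}F(\zeta')\,dA(\zeta').$$
By (5.1),
$$(\Delta D_1+F)(\zeta)\le Cd^{-2}\int_{B(\zeta,d/2)}F\,dA\le C\delta\,\vartheta(\zeta).$$
Thus $\Delta(\psi D+D_1)\le2\pi(1+C\delta)\nu$. So $D_\delta=(\psi D+D_1)/(1+C\delta)$ is a defect with compact support in $\Lambda_0$.

For each $t_0$, Fubini's theorem and (5.1) give
$$\int_{t\le t_0}D_1\,dA\le C\delta\int_{t\le t_0+1}H\,dA\le C\delta\,\nu(\{t\le t_0+2\}).$$
Returning to the variable $z$, we conclude that $D_\delta\to D$ in $L_{1,\mathrm{loc}}(\mathbb C)$ for $\delta\to0$. The positive measures $\mu_{D_\delta}$ then converge vaguely to $\mu_D$. $\square$

Theorem 5.1 and Lemma 5.3 together give the main result.

**Theorem 5.4.** *Let $P$ be a strongly elliptic scalar classical $\psi$do of positive order on a closed connected manifold of dimension $n\ge2$, whose principal symbol $p$ is nondegenerate. Then $\operatorname{Lim}(P+S)\subset\mathcal M(p)$ for all $S\in\Psi^{-\infty}$, and*
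$$\operatorname{Lim}(P+S)=\mathcal M(p)\quad\text{for generic }S\in\Psi^{-\infty}.$$

## 6. Singular Green operators and differential operators

### 6.1 The Krein resolvent formula

Let $\Omega\subset\mathbb R^{n+1}$ be a smooth bounded domain with connected boundary $X$ and exterior normal $\vec n$. Let $A=1-\sum_j\partial_j^2$, with Dirichlet realization $A_\gamma$ and Poisson operator $K_\gamma$. Let $\widetilde A$ be the realization with the boundary condition
$$\partial_{\vec n}u+(Y+S)(u|_X)=0,$$
where $Y$ is a real smooth vector field on $X$ and $S\in\Psi^{-\infty}$.

**Theorem 6.1.** *Suppose that $Y$ is not a Killing field. For generic $S$, the operator $\widetilde A$ is invertible, and the nonzero eigenvalues of $G=\widetilde A^{-1}-A_\gamma^{-1}$, ordered by decreasing modulus, are such that $|\lambda_j(G)|\,j^{2/n}$ has no limit.*

In contrast, $s_j(G)\,j^{2/n}$ converges to a positive constant, by [G84].

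*Proof.* The operator $L=\partial_{\vec n}K_\gamma+Y+S$ has principal symbol $|\xi|+i\langle Y,\xi\rangle$. It has index zero, so it is invertible for an open dense set of $S$. For these $S$ one has $G=K_\gamma L^{-1}K_\gamma^*$, cf. [G14], (1.2).

The operator $P_1=K_\gamma^*K_\gamma$ is a positive elliptic $\psi$do with principal symbol $(2|\xi|)^{-1}$. Commuting the factors, we see that the nonzero eigenvalues of $G$ are the reciprocals of those of $P_1^{-1}L$. For this operator,
$$p=2|\xi|\big(|\xi|+i\langle Y,\xi\rangle\big),\qquad b=4|\xi|\,\{|\xi|^2,\langle Y,\xi\rangle\}\not\equiv0.$$
Since $S\mapsto P_1^{-1}S$ is a homeomorphism of $\Psi^{-\infty}$, Corollary 5.2 applies. $\square$

### 6.2 Perturbation by a potential

Now let $P$ be a strongly elliptic *differential* operator on $X$ with $P^*u=\overline{P\bar u}$. We use the following special case of [BMS10], Theorem 1.1, with variances decaying faster than any power, as that theorem allows:

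*There is a centred Gaussian random function $q$, almost surely in $C^\infty(X)$, such that $P+q$ almost surely satisfies* (ii).

To obtain this case, apply the theorem to $-P$, taking the left half-plane as the sector. Its edges do not meet the range of the symbol. The statement also applies to $P+V_0$ for any smooth $V_0$, and a centred Gaussian measure gives positive mass to every neighbourhood of $0$. Hence
$$\{V\in C^\infty(X)\mid P+V\text{ satisfies (ii)}\}\ \text{ is dense in }C^\infty(X).\tag{6.1}$$
We combine this with the complex deformation method of Aguilar and Combes [AC71]; compare also [MS02].

**Theorem 6.2.** *Assume in addition that $P$ has real analytic coefficients in some coordinate patch, and that in this patch*
$$I(x):=\int_{|p(x,\xi)|\le1}\xi\,b(x,\xi)\,d\xi\not\equiv0.\tag{6.2}$$
*Then for generic complex $V\in C^\infty(X)$, the counting function of $P+V$ satisfies*
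$$\liminf_{r\to\infty}N(r)r^{-n/m}<c_p\le\limsup_{r\to\infty}N(r)r^{-n/m}.$$

*Proof.* Choose a real smooth vector field $W$, compactly supported in the patch, with $\int W\cdot I\,dx\ne0$. Let $\mathcal P$ be the set of $V\in C^\infty(X)$ that agree with a polynomial near $\operatorname{supp}W$. It is dense in $C^\infty(X)$.

For $V\in\mathcal P$ and small real $t$, conjugate $P+V$ by the diffeomorphism $x\mapsto x+tW(x)$. The resulting operator $P_{V,t}$ has principal symbol
$$p_t(x,\xi)=p\big(x+tW(x),\,((1+tW'(x))^{-1})^{\mathsf T}\xi\big).$$
It extends to a holomorphic family of strongly elliptic operators on a complex disc $|t|\le t_0$, where $t_0$ is *independent of* $V$.

For a large constant $C$ and an integer $k>n/m$, the regularized determinant $\det_k\big(1-\lambda(P_{V,t}+C)^{-1}\big)$ is holomorphic in $t$. It is independent of $t$ for real $t$, by similarity. So all the $P_{V,t}$ have the same eigenvalues, with multiplicities.

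We compute the variation of the Weyl constant for imaginary $t$. By homogeneity, $c_{p_t}$ is a fixed positive multiple of $\int e^{-|p_t|^2}dx\,d\xi$. Since $\partial_tp_t|_{t=0}=\{W\cdot\xi,p\}$, integration by parts gives
$$\frac d{dy}\Big|_{y=0}\int e^{-|p_{iy}|^2}dx\,d\xi=-4\int(W\cdot\xi)\,b\,(1-|p|^2)\,e^{-|p|^2}dx\,d\xi.$$
The function $(W\cdot\xi)\,b$ is homogeneous of degree $2m$. Radial integration therefore produces the nonzero factor $\Gamma(1+\frac n{2m})-\Gamma(2+\frac n{2m})$, and the right-hand side is a nonzero multiple of $\int W\cdot I\,dx$. We can thus fix a small real $y$ and a number $c'$ with $c_{p_{iy}}<c'<c_p$.

The singular values of $(P_{V,iy}+C)^{-1}$ satisfy $s_j\sim(c_{p_{iy}}/j)^{m/n}$, cf. [G14], Theorem 2.5. Its eigenvalues satisfy Weyl's inequalities $\prod_{j\le k}|\lambda_j|\le\prod_{j\le k}s_j$, so their moduli cannot eventually exceed $s_j$ by a fixed factor greater than $1$. Hence, for all $V\in\mathcal P$,
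$$\liminf_{r\to\infty}N(r)r^{-n/m}\le c_{p_{iy}}<c'.\tag{6.3}$$

For $j\in\mathbb N$ consider the open sets
$$\{V\mid N(r)<c'r^{n/m}\text{ for some }r>j\},$$
$$\{V\mid N(r-0)>(c_p-\tfrac1j)\,r^{n/m}\text{ for some }r>j\}.$$
They are dense by (6.3) and (6.1), respectively. Baire's theorem completes the proof. $\square$

**Example 6.3.** On the flat torus $\mathbb T^n$, let $P=-\operatorname{div}(a\nabla)$ with $a$ real analytic and $\operatorname{Re}a>0$. By (1.1), $I(x)$ is a positive multiple of $d\arg a(x)$. Theorem 6.2 therefore applies as soon as $\arg a$ is not constant, for instance when $a=1+i\varepsilon\cos x_1$. In particular, there are smooth differential operators without eigenvalue asymptotics whose coefficients are arbitrarily close in $C^\infty$ to those of the Laplacian.
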